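\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spl}{sp}

\title{Regular subgraphs of nearly full degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For which $r$ and $k$ does every simple $r$-regular graph contain a $k$-regular subgraph? This question generalizes the Berge--Sauer conjecture. For even $r$ and odd $k$, earlier methods stop near $k=r/2$. We prove that every graph with maximum degree $\Delta$ and minimum degree $\delta$ contains a $k$-regular subgraph for all $k\le\Delta-C(\Delta-\delta)-C\Delta^{2/3}$, where $C$ is an absolute constant. The term $\Delta^{2/3}$ is best possible up to the constant, already for regular graphs of even degree. For large odd $r$, we answer the question exactly.
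\end{abstract}

\maketitle

\section{Introduction}

For which integers $1\le k\le r$ does every $r$-regular graph contain a $k$-regular subgraph? The case $(r,k)=(4,3)$ is the Berge--Sauer conjecture, proved by Tashkinov~\cite{Tas82}. If $r$ and $k$ are both even, the answer is positive by Petersen's theorem~\cite{Petersen}. Tashkinov~\cite{Tas88} later settled the question for multigraphs with loops. This leaves the problem for simple graphs, particularly for even $r$ and odd $k$. Indeed, a triangle whose edges have multiplicity $r/2$ has no regular subgraph of odd degree greater than $r/2$, so any proof in that range must use simplicity.

The algebraic method of Alon, Friedland and Kalai~\cite{AFK} finds $k$-regular subgraphs in graphs with almost equal degrees, but it needs maximum degree at least $2k-2$. Chakraborti, Janzer, Methuku and Montgomery~\cite[Theorem~1.13]{CJMM} allow any bounded ratio between the maximum and average degrees, and reach all $k$ up to a small multiple of the average degree. Answering a question of Alon and Mubayi~\cite{Alon}, Sivashankar~\cite{Siv} showed that an $r$-regular graph has a $k$-regular subgraph missing only a proportion $O(k/\sqrt r)$ of its vertices, and asked what happens as $k$ grows with $r$. For $k$ beyond about $r/2$, nearly spanning subgraphs need not exist (see the remark ending Section~\ref{sec:sharp}). For even $r$ and odd $k$ in this range, we know of no earlier general result giving even a nonempty one.

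We show that $k$ can be taken as large as $(1-o(1))r$, and we determine the order of the error term.

\begin{itemize}
\item Theorem~\ref{thm:main} gives a $k$-regular subgraph in every graph with maximum degree $\Delta$ and minimum degree $\delta$ whenever $k\le\Delta-C(\Delta-\delta)-C\Delta^{2/3}$. For $r$-regular graphs, this covers all $k\le r-Cr^{2/3}$.
\item Theorem~\ref{thm:even} gives, for all large even $r$ and all odd $k\ge r-r^{2/3}/10$, an $r$-regular graph with no $k$-regular subgraph.
\item Theorem~\ref{thm:odd} shows, for large odd $r$, that every $r$-regular graph has a $k$-regular subgraph if and only if $k$ is odd or $k<r+5-2\sqrt{r+3}$.
\end{itemize}

In particular, a graph whose degrees are all $(1+o(1))d$ has a regular subgraph of degree $(1-o(1))d$ as $d\to\infty$, regardless of its number of vertices.

To prove Theorem~\ref{thm:main}, we construct a subgraph with edge weights close to one and exactly equal weighted degrees. We then apply Edmonds' factor polytope, which Sivashankar~\cite{Siv} used for $k=2$. Degrees are first made nearly equal by random vertex deletion, a weighted variant of the process in~\cite{CJMM}. What remains is a divisibility constraint across every sparse cut. We meet all these constraints at once by restoring some vertices set aside at the start. The vertices are selected using the orientation theorem behind the weak $3$-flow conjecture, due to Thomassen~\cite{Tho12} and Lov\'asz, Thomassen, Wu and Zhang~\cite{LTWZ}, in the form proved by Hasanvand~\cite{Has}. Thomassen~\cite{Tho14} previously applied such orientations to factors with degrees prescribed modulo $k$.

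Graphs are finite and simple, and regular subgraphs are nonempty. Multigraphs may have loops, which count twice towards degrees. We write $\partial_FS$ for the set of edges of $F$ leaving $S$, and $e(S)$ and $e(S,T)$ for the numbers of edges inside $S$ and between disjoint sets $S,T$. Given edge weights $x$, the \emph{weighted degree} $d_x(v)$ is the total weight at $v$. For a real function $f$ and a set $S$, put $f(S)=\sum_{s\in S}f(s)$. Logarithms are natural and implicit constants are absolute.

\section{A general existence theorem}\label{sec:general}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every graph with maximum degree $\Delta$ and minimum degree $\delta$ contains a $k$-regular subgraph for every integer $k$ with
\[
1\le k\le\Delta-C(\Delta-\delta)-C\Delta^{2/3}.
\]
\end{theorem}

The main work lies in the following weighted statement.

\begin{lemma}\label{lem:weighted}
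There are absolute constants $\eps_0,C_0>0$ with the following property. Let $r^{-1/3}\le\eps\le\eps_0$, and let $G$ be a nonempty graph with all degrees in $[(1-\eps)r,r]$. Then $G$ has a nonempty $(3r/4)$-edge-connected subgraph $H$ of even order, with edge weights in $[3/4,1+C_0\eps]$, in which every weighted degree equals $r$.
\end{lemma}

We remove the weights using Edmonds' theorem~\cite{Edmonds}; see also~\cite[Chapter~33]{Schrijver} and, for loops,~\cite{Kobayashi}. A \emph{$k$-factor} is a spanning $k$-regular subgraph.

\begin{lemma}[Edmonds]\label{lem:edmonds}
Let $H$ be a multigraph with weights $x_e\in[0,1]$ whose weighted degrees all equal the integer $k$. Suppose that
\begin{equation}\label{eq:edmonds}
\sum_{e\in\partial_HS\setminus A}x_e+\sum_{e\in A}(1-x_e)\ge1
\end{equation}
whenever $S\subseteq V(H)$, $A\subseteq\partial_HS$ and $k|S|+|A|$ is odd. Then $x$ is a convex combination of indicator vectors of $k$-factors of $H$.
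\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $k=1$ is trivial, so let $k\ge2$. Set $C=\max\{1/\eps_0,C_0+1\}$, $r=\Delta$ and $\eps=(\Delta-\delta)/r+r^{-1/3}$. The hypothesis reads $k\le(1-C\eps)r$, which implies $\eps\le\eps_0$. Take $H$ from Lemma~\ref{lem:weighted} and multiply its weights by $k/r$. The new weights lie in $[3/(2r),1-\eps]$, and all weighted degrees equal $k$.

If $S$ is empty or equals $V(H)$, there is no condition~\eqref{eq:edmonds} to check, since $H$ has even order. For any other $S$, the left side has at least $3r/4$ terms, each at least $3/(2r)$. Hence $H$ has a $k$-factor.
\end{proof}

\section{Proof of Lemma~\ref{lem:weighted}}\label{sec:proof}

Fix $G,r,\eps$ as in the lemma. We take $\eps_0$ sufficiently small, so $r\ge\eps_0^{-3}$ is sufficiently large. The standard probabilistic tools used below can be found in~\cite{AS}.

We will set aside a sparse reservoir of vertices and find, among the others, a well-connected subgraph with weighted degrees just below $r$. Restoring a reservoir vertex adds total weight $r$ to its neighbourhood. We choose which vertices to restore so that the remaining errors can be cancelled by a small flow. The first two subsections prepare the well-connected subgraph.

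\subsection{Nearly equal weighted degrees}

\begin{lemma}\label{lem:regularize}
Let $F$ be a nonempty graph with maximum degree at most $r$ and weights $x_e\in(0,2]$. Let $r^{1/2}\le\sigma\le r/100$. Suppose that $t:V(F)\to[r/2,r]$ satisfies $0\le t-d_x\le\sigma$, with $t=d_x$ outside a set $X$. Then $F$ has a nonempty induced subgraph with weights $x'$ such that
\[
|\log(x'_e/x_e)|=O(\sigma/r),\qquad 0\le t-d_{x'}\le r^{0.07}.
\]
Every vertex at distance more than $8$ from $X$ keeps all its edges and their weights.
\end{lemma}

\begin{proof}
We describe a step that works whenever $9\log^2r\le\sigma\le r/100$ and the weights are $O(1)$. Keep each vertex $v$ independently with probability $p_v=d_x(v)/t(v)\ge1-2\sigma/r$, and give a surviving edge $uv$ weight $x_{uv}/(p_up_v)$. For each $v$, the variable
\[
Z_v=\sum_{\substack{u\in N(v)\\u\text{ kept}}}\frac{x_{uv}}{p_up_v}
\]
has mean $t(v)$, variance $O(\sigma)$ and bounded independent summands. Put $h=\sqrt\sigma\log r\le\sigma$. Bernstein's inequality gives $\Prob(|Z_v-t(v)|>h)\le e^{-\Omega(\log^2r)}$. Each of these events is independent of all but at most $r^2$ others, so the local lemma gives an outcome in which none occurs. Since $Z_v>0$, some vertex is kept.

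If $v$ has no neighbour in $X$, then $Z_v=t(v)$. Multiply by $1-2h/r$ the weight of each edge incident with a neighbour of $X$. As $r/2\le t\le r$, every surviving vertex $v$ now has weighted degree in $[t(v)-3h,t(v)]$. Weights have changed by factors $e^{O(\sigma/r)}$, and nothing has changed at distance more than $2$ from $X$.

Thus one step replaces $\sigma$ by $3\sqrt\sigma\log r$, which lies between $9\log^2r$ and $\sigma$. After four steps the error is at most $9r^{1/16}\log^2r\le r^{0.07}$.
\end{proof}

\subsection{A well-connected subgraph}

Set $\lambda=r^{4/3}$. We would like to pass repeatedly to one side of a sparse cut. The difficulty is that the same vertex could lose edges each time. An exponential potential prevents these losses from accumulating.

\begin{lemma}\label{lem:connected}
Let $\alpha\ge r^{-1/3}$ be at most a sufficiently small absolute constant. Every nonempty graph with degrees in $[(1-\alpha)r,r]$ has a nonempty subgraph $F$, weights $x_e=1+O(\alpha)$ on $F$, and a set $J\subseteq E(F)$ such that:
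\begin{enumerate}
\item[(a)] $0\le r-d_x(v)\le r^{0.1}$ for every $v\in V(F)$;
\item[(b)] $|J|\le r^{1.03}$, and each vertex meets at most $r^{0.52}$ edges of $J$;
\item[(c)] if $|S|,|V(F)\setminus S|\ge r/8$, then $|\partial_FS|\ge\lambda$ or $|J\cap\partial_FS|\ge r\log r$;
\item[(d)] either $F$ is bipartite, or it cannot be made bipartite by deleting at most $2\lambda$ edges.
\end{enumerate}
In particular, $F$ has minimum degree $(1-O(\alpha))r$.
\end{lemma}

\begin{proof}
It suffices to obtain (a)--(c). Indeed, if (d) then fails, delete at most $2\lambda$ edges to make $F$ bipartite, and delete the at most $4r^{2/3}$ vertices that lose more than $r^{2/3}$ edges. What remains is bipartite with minimum degree $(1-O(\alpha))r$, and we apply the result for (a)--(c) to it.

Apply Lemma~\ref{lem:regularize} with all weights one and $t=r$. This gives a subgraph $F_0$ with weights $x^0_e=1+O(\alpha)$ and $0\le r-d_{x^0}\le r^{0.07}$. Let $A$ be a large absolute constant. A nonempty subgraph $F\subseteq F_0$ with weights $x$ and a function $\ell:V(F)\to[0,\infty)$ is \emph{admissible} if, for all its edges and vertices,
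\[
|\log(x_{uv}/x^0_{uv})|\le Ar^{-1/3}(\ell(u)+\ell(v)),\qquad
0\le r-d_x(v)\le r^{0.07}+r^{0.08}\ell(v),
\]
and if $\Phi(V(F))\le r^{20}$, where $\Phi(v)=r^{\ell(v)}-1$. The triple $(F_0,x^0,0)$ is admissible. Choose an admissible triple with the fewest vertices. Since $\ell\le21$, it satisfies $x_e=1+O(\alpha)$ and (a). In particular, $F$ has minimum degree at least $0.9r$.

We claim that no nonempty proper subset $Y\subset V(F)$ with $|\partial_FY|\le r^2$ satisfies either of the following:
\begin{enumerate}
\item[(I)] each vertex of $Y$ has at most $r^{0.6}$ neighbours outside $Y$, and $\Phi(Y)\le r^{20}/2$;
\item[(II)] each vertex of $Y$ has at most $7r^{2/3}$ neighbours outside $Y$, and $\Phi(Y)\le3r^{19.99}$.
\end{enumerate}
Given such a set, apply Lemma~\ref{lem:regularize} to $F[Y]$, taking $t$ to be the weighted degree in $F$. Use $\sigma=2r^{0.6}$ in case (I) and $\sigma=14r^{2/3}$ in case (II). We may take $|X|\le r^2$, so at most $2r^{10}$ vertices are affected. Increase $\ell$ by $\kappa$ on those that survive, where $\kappa=r^{-0.01}$ in case (I) and $\kappa=1/200$ in case (II).

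The logarithm of a weight changes by $O(\sigma/r)\le Ar^{-1/3}\kappa$, provided $A$ is large enough. A weighted degree does not increase, and falls by at most $r^{0.07}\le r^{0.08}\kappa$. The new potential is at most $r^\kappa(\Phi(Y)+2r^{10})\le r^{20}$. We have found a smaller admissible triple, which proves the claim.

Put $D=\lceil r^{0.01}\rceil$ and start with the partition of $V(F)$ into one part. While there are fewer than $D$ parts, split a part, if possible, into two sets of size at least $r/8$ with fewer than $\lambda$ edges between them. Fewer than $D\lambda$ edges join different parts.

Suppose that we reach $D$ parts. By averaging, some part $P$ has $|\partial_FP|\le6\lambda$ and $\Phi(P)\le3r^{20}/D$. Remove from $P$ the at most $6r^{2/3}$ vertices with more than $r^{2/3}$ neighbours outside $P$. The remaining set has at most $6\lambda+6r^{5/3}\le r^2$ boundary edges and satisfies (II), a contradiction. Hence the process stops because no part can be split.

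For each pair of parts $P,Q$, choose a maximal set $J_{PQ}$ of edges between them subject to having maximum degree at most $\lceil\sqrt r\rceil$ and size at most $m=\lceil2r\log r\rceil$. The union $J$ of these sets satisfies (b). Call $P,Q$ \emph{linked} if $|J_{PQ}|=m$.

The graph of linked pairs is connected. Otherwise, some component has union $Y'$ with $\Phi(Y')\le r^{20}/2$. Let $Z$ consist of the vertices having degree $\lceil\sqrt r\rceil$ in some $J_{PQ}$, so $|Z|\le2r^{0.53}$. By maximality, every edge leaving $Y=Y'\setminus Z$ belongs to $J$ or ends in $Z$. Thus $|\partial_FY|\le r^2$ and $Y$ satisfies (I), again a contradiction.

Finally, let $S$ be as in (c), with $|\partial_FS|<\lambda$. In each part $P$, let $M_P$ be the smaller of $P\cap S$ and $P\setminus S$. Since $P$ cannot be split, $|M_P|<r/8$. Every vertex of $M_P$ therefore has at least $r/2$ edges leaving $M_P$, and each of these lies in $\partial_FS$ or joins different parts. Consequently,
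\[
\sum_P|M_P|\le4(D+1)\lambda/r\le r^{0.35}.
\]
Both sides of the cut must then contain a set $P\setminus M_P$. By connectivity, two such sets on opposite sides come from linked parts. At least $m-r^{0.35}\lceil\sqrt r\rceil\ge r\log r$ edges of $J$ join them, proving (c).
\end{proof}

\subsection{The reservoir}

Fix $\eta=O(\eps)$ with $\eta\ge\eps$ such that Lemma~\ref{lem:connected} with $\alpha=2\eps$ guarantees minimum degree at least $(1-\eta/4)r$. Set $\zeta=r^{-0.8}$.

The \emph{double cover} $\widetilde G$ has two \emph{lifts} $v^+,v^-$ of each vertex $v$ of $G$, and two lifts $u^+v^-,u^-v^+$ of each edge $uv$. Our reservoir will consist of disjoint sets $W_+,W_-\subseteq V(G)$. For a sign $\tau$, a vertex $w\in W_\tau$ and a set $P\subseteq V(\widetilde G)$, write
\[
N_w=\{v^\tau:v\in N_G(w)\},\qquad
W_\tau(P)=\{w\in W_\tau:|N_w\cap P|\ge(1-2400\eta)r\}.
\]

\begin{lemma}\label{lem:reservoir}
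We can choose $W_+,W_-$ so that, for both signs $\tau$:
\begin{enumerate}
\item[(a)] every vertex of $G$ has at most $2\zeta r$ neighbours in $W_\tau$;
\item[(b)] every $P\subseteq V(\widetilde G)$ with $2e(P)\ge(1-\eta)r|P|$ satisfies $|W_\tau(P)|\ge\zeta|P|/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
We approximate $P$ from a small sample, as in Sapozhenko's container method~\cite{Sap}. For $Y\subseteq V(\widetilde G)$, let $Q(Y)$ be the set of vertices with at least $\frac12\log^2r$ neighbours in $Y$. Let $I_\tau(Y)$ be the set of $w\in V(G)$ that have at least $(1-400\eta)r$ neighbours $v$ with $v^\tau\in Q(Y)$. We first arrange (a) together with
\begin{equation}\label{eq:sample}
|W_\tau\cap I_\tau(Y)|\ge\tfrac12\zeta|I_\tau(Y)|-|Y|\log^2r\qquad\text{for all $Y$ and $\tau$.}
\end{equation}

Join two vertices of $Y$ if their distance in $\widetilde G$ is at most four. Whether $w\in I_\tau(Y)$ depends only on the vertices of $Y$ within distance two of $w^{-\tau}$. Hence $I_\tau(Y)$ is the disjoint union of the sets $I_\tau(Y')$ over the components $Y'$ of this auxiliary graph. It suffices to ensure~\eqref{eq:sample} when $Y$ has one component.

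Independently place each vertex in $W_+$, in $W_-$ or in neither, with probabilities $\zeta$, $\zeta$ and $1-2\zeta$. Give a failure of~\eqref{eq:sample} \emph{size} $|Y|$, and a failure of (a) at a vertex size one. A binomial variable $Z$ satisfies $\E e^{-Z}\le e^{-\E Z/2}$, so $\Prob(Z<\E Z/2-t)\le e^{-t}$. Together with Chernoff's bound for (a), this shows that an event of size $j$ has probability at most $e^{-j\log^2r}$.

Such an event depends on at most $jr^2$ vertices. Each vertex affects at most $r^{O(j)}$ events of size $j$, by the usual bound on the number of connected sets. Assign to each event of size $j$ the number $e^{-(j/2)\log^2r}$. These numbers sum to at most $j$ over the events sharing a vertex with a given event of size $j$. Since $e^{-j\log^2r}\le e^{-(j/2)\log^2r}e^{-2j}$, the general local lemma gives (a) and~\eqref{eq:sample}.

Now let $P$ be a nonempty set as in (b), and write $d_P(v)$ for the number of neighbours of $v$ in $P$. Form $Y\subseteq P$ by taking each vertex independently with probability $\log^2r/r$, and put $Q=Q(Y)$. By Markov's inequality, a vertex $v\notin P$ lies in $Q$ with probability at most $2d_P(v)/r$. Thus $\E|Q\setminus P|\le2\eta|P|$. All but $10\eta|P|$ vertices of $P$ have $d_P(v)\ge0.9r$, and by Chernoff's bound each of these misses $Q$ with probability at most $\eta$. Hence $\E|P\mathbin\triangle Q|\le13\eta|P|$, and we can fix $Y$ with
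\[
|Y|\le3|P|\log^2r/r,\qquad |P\mathbin\triangle Q|\le39\eta|P|.
\]

It follows that $\sum_{v\in P}(r-d_Q(v))\le40\eta r|P|$, so at most $|P|/10$ vertices of $P$ have $d_Q(v)<(1-400\eta)r$. Each side of $\widetilde G$ contains at least $e(P)/r\ge(1-\eta)|P|/2$ vertices of $P$. Therefore $|I_\tau(Y)|\ge|P|/3$, and~\eqref{eq:sample} gives $|W_\tau\cap I_\tau(Y)|\ge\zeta|P|/7$. By (a), at most
\[
\frac{2\zeta r\cdot39\eta|P|}{2000\eta r}=0.039\,\zeta|P|
\]
vertices $w\in W_\tau$ have $|N_w\cap(Q\setminus P)|>2000\eta r$. All other members of $W_\tau\cap I_\tau(Y)$ lie in $W_\tau(P)$, which proves (b).
\end{proof}

Fix this reservoir. Apply Lemma~\ref{lem:connected} to $G-(W_+\cup W_-)$ with $\alpha=2\eps$, obtaining $F,x,J$. We define a bipartite graph $B\subseteq\widetilde G$ as follows. If $F$ is bipartite, let $B$ be the copy of $F$ that uses positive lifts on one class and negative lifts on the other. Otherwise, let $B$ be the double cover of $F$. Write $V=V_+\cup V_-$ for the vertex set of $B$, divided by sign. For the rest of this section, $\partial S$, $e(S)$ and $e(S,T)$ refer to $B$.

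Call an edge of $B$ \emph{special} if it lifts an edge of $J$. We claim that
\begin{equation}\label{eq:largecuts}
\text{if $|S|,|V\setminus S|\ge r/2$, then $\partial S$ has at least $\lambda$ edges or at least $r\log r$ special edges.}
\end{equation}
This is immediate if $F$ is bipartite. Otherwise, let $U_j$ be the set of vertices of $F$ with exactly $j$ lifts in $S$. Every edge between different sets $U_j$ has a lift in $\partial S$. If two of the sets have size at least $r/8$, then Lemma~\ref{lem:connected}(c) gives the claim. If not, the bounds on $|S|$ and $|V\setminus S|$ force $|U_0|,|U_2|<r/8$.

Suppose in this last case that $|\partial S|<\lambda$. Delete from $F$ the edges having a lift in $\partial S$ and the edges inside $U_0\cup U_2$. There are at most $\lambda$ of the latter, since each vertex of $U_0\cup U_2$ has most of its neighbours in $U_1$. Every remaining edge joins two vertices of $U_1$ whose lifts in $S$ have opposite signs. This contradicts Lemma~\ref{lem:connected}(d) and proves~\eqref{eq:largecuts}.

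\subsection{Selecting stars}

We next choose stars centred in the reservoir. They must be plentiful in every set with small boundary, but contribute little to any cut. Set
\[
\beta=2r^{0.1},\qquad\gamma=r^{-0.4},\qquad
\spl(L,S)=\min\{|L\cap S|,|L\setminus S|\}.
\]

\begin{lemma}\label{lem:stars}
For each sign $\tau$, there are a set $T_\tau\subseteq W_\tau$ and sets $L_w\subseteq N_w\cap V$ for $w\in T_\tau$ such that $|L_w|\ge(1-2400\eta)r$ and, for every $S\subseteq V$,
\begin{align}
\sum_{w\in T_\tau}\spl(L_w,S)&\le\gamma|\partial S|,\label{eq:thin}\\
\beta|S|&\le2\gamma|\partial S|+\sum_{w\in T_\tau}|L_w\cap S|.\label{eq:dense}
\end{align}
\end{lemma}

\begin{proof}
Put $\mu=\beta/r^{0.6}=2r^{-0.5}$. Call a nonempty set $K\subseteq V$ \emph{good} if every $S\subseteq K$ satisfies
\begin{align}
\sum_{w\in W_\tau(K)}\spl(N_w\cap K,S)&\le\gamma\,e(S,K\setminus S),\label{eq:good1}\\
\beta|S|+\mu\,e(S,V\setminus K)&\le\gamma\,e(S,K\setminus S)+\sum_{w\in W_\tau(K)}|N_w\cap S|.\label{eq:good2}
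\end{align}
We claim that every nonempty $X\subseteq V$ with $|\partial X|\le r^{0.6}|X|$ contains a good set.

Suppose not. Starting from the family $\{X\}$, repeatedly take a member $K$ and a subset $S$ witnessing that it is not good. If $S$ violates~\eqref{eq:good1}, replace $K$ by $S$ and $K\setminus S$; both are nonempty. Otherwise $S$ violates~\eqref{eq:good2}, and we discard $S$, retaining $K\setminus S$ if it is nonempty. Eventually $X$ is partitioned into discarded sets $S_1,S_2,\ldots$. Let $E_1$ and $E_2$ be the sums of $e(S,K\setminus S)$ over the two kinds of step. Then
\[
\sum_j|\partial S_j|=|\partial X|+2E_1+2E_2.
\]

In a step of the first kind, charge the term for $w$ to the vertices of the smaller piece of $N_w\cap K$. The new set containing this piece has at most $r/2$ vertices of $N_w$, so these vertices are never charged for $w$ again. Lemma~\ref{lem:reservoir}(a) gives $\gamma E_1\le2\zeta r|X|$, that is, $E_1\le2r^{0.6}|X|$.

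Now sum the violations of~\eqref{eq:good2}, using $W_\tau(S)\subseteq W_\tau(K)$. We obtain
\[
\gamma E_2+\frac r2\sum_j|W_\tau(S_j)|
\le\beta|X|+\mu\bigl(|\partial X|+2E_1+2E_2\bigr)
\le6\beta|X|+\frac\gamma2E_2.
\]
Hence $E_2=O(r^{0.5}|X|)$ and $\sum_j|W_\tau(S_j)|=O(r^{-0.9}|X|)$. On the other hand, $B$ has minimum degree at least $(1-\eta/4)r$ and $\eta r\ge r^{2/3}$, so
\[
\sum_j\bigl(r|S_j|-2e(S_j)\bigr)\le\frac{\eta r}4|X|+O(r^{0.6}|X|)\le\frac{\eta r}2|X|.
\]
At least half of $X$ therefore lies in sets $S_j$ to which Lemma~\ref{lem:reservoir}(b) applies. This gives $\sum_j|W_\tau(S_j)|\ge r^{-0.8}|X|/20$, a contradiction. The claim follows.

Choose a maximal family of disjoint good sets $K_i$, and let $R=V\setminus\bigcup_iK_i$. The sets $W_\tau(K_i)$ are disjoint. Let $T_\tau$ be their union, and put $L_w=N_w\cap K_i$ for $w\in W_\tau(K_i)$. Summing~\eqref{eq:good1} for the sets $S\cap K_i$ proves~\eqref{eq:thin}. By maximality and the claim,
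\[
\beta|S\cap R|\le\mu|\partial(S\cap R)|\le\mu|\partial S|+\mu\sum_ie(S\cap K_i,V\setminus K_i).
\]
Adding~\eqref{eq:good2} for the sets $S\cap K_i$ and using $\mu\le\gamma$ proves~\eqref{eq:dense}.
\end{proof}

\subsection{Rounding across all cuts}

We use the following refinement by Hasanvand~\cite{Has} of the results in~\cite{Tho12,LTWZ}.

\begin{lemma}[Hasanvand]\label{lem:orientation}
Let $q$ be a positive integer and $M$ a $(3q-3)$-edge-connected loopless multigraph. If $p:V(M)\to\mathbb Z$ satisfies $\sum_vp(v)\equiv|E(M)|\pmod q$, then $M$ has an orientation with $d^+(v)\equiv p(v)\pmod q$ and $|d^+(v)-d_M(v)/2|<q$ for every $v$.
\end{lemma}

\begin{lemma}\label{lem:rounding}
Let $N$ be a graph with nonnegative edge capacities, and let $T\subseteq V(N)$. Suppose that every cut separating two vertices of $T$ has capacity at least $2$. If $a:T\to\mathbb R$ has integer sum, then there is $a':T\to\mathbb Z$ with $|a-a'|<1$ such that, for every $S\subseteq V(N)$, the capacity of $\partial_NS$ is at least $|a(S\cap T)-a'(S\cap T)|$.
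\end{lemma}

\begin{proof}
We may assume that all the data are rational. To see this, approximate the capacities from above, and approximate $a$ while preserving its sum and its integer entries. There are only finitely many candidates for $a'$, so we can pass to a limit.

Let $q$ be a common denominator, and replace an edge of capacity $c$ by $2qc$ parallel edges. All degrees are now even. By Lov\'asz's splitting theorem~\cite{Lovasz}, at any nonisolated vertex $v$ of such a multigraph we can replace some pair $uv,vw$ by $uw$ while preserving the edge-connectivity between every two other vertices. This operation increases no cut. Split off all vertices outside $T$, discarding loops. We obtain a $4q$-edge-connected multigraph $M$ on $T$ with even degrees.

Apply Lemma~\ref{lem:orientation} with $p(v)=d_M(v)/2+qa(v)$. Then $d^+(v)-d_M(v)/2=q(a(v)-a'(v))$ for integers $a'(v)$ with $|a(v)-a'(v)|<1$. The sum of the left side over $S\cap T$ has absolute value at most $|\partial_M(S\cap T)|/2$. This is at most $q$ times the capacity of $\partial_NS$.
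\end{proof}

\subsection{Correcting the degrees}

First lower the weights on $F$ by setting
\[
x'_e=(1-2/r)x_e-\tfrac1{10}\mathbf 1_{e\in J}.
\]
Each vertex then has deficiency $r-d_{x'}(v)$ between $2$ and $r^{0.1}+2+d_J(v)/10$. Distribute this deficiency among its lifts in $V$, obtaining $b:V\to[0,\infty)$ such that
\begin{equation}\label{eq:parity}
\frac{b(V_+)-b(V_-)}r\ \text{ is an integer with the same parity as $|V(F)|$.}
\end{equation}
If $F$ is bipartite, each vertex has one lift in $V$, and the quotient equals $|V_+|-|V_-|$. Otherwise, the total deficiency is at least $2|V(F)|\ge r$. Dividing all deficiencies in a suitable common ratio then makes the quotient $0$ or $1$, as required.

Every $S\subseteq V$ satisfies $b(S)\le\beta|S|+\gamma|\partial S|$. Indeed, if $|S|\le r/4$, then $|\partial S|\ge r|S|/2$, and $J$ contributes at most $r^{0.52}|S|\le\gamma|\partial S|$. For larger $S$, it contributes at most $|J|\le4r^{0.03}|S|$. By~\eqref{eq:dense}, for either sign $\tau$,
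\[
b(S\cap V_\tau)\le3\gamma|\partial S|+\sum_{w\in T_\tau}|L_w\cap S|.
\]
The max-flow min-cut theorem therefore lets us send the supplies $b(v)$, $v\in V_\tau$, to the vertices of $T_\tau$. Each edge of $B$ carries at most $3\gamma$, and $w$ receives at most one unit from each vertex of $L_w$. Let $ry(w)$ be the total received by $w$, so $0\le y(w)\le1$.

Put $T=T_+\cup T_-$. Let $\chi$ be $1$ on $V_+\cup T_+$ and $-1$ on $V_-\cup T_-$. For $S\subseteq V$, let $T_S$ consist of those $w\in T$ for which more than half of $L_w$ lies in $S$. Conservation of the two flows and~\eqref{eq:thin} give
\begin{equation}\label{eq:fractional}
\Bigl|\sum_{v\in S}\chi(v)b(v)-r\sum_{w\in T_S}\chi(w)y(w)\Bigr|\le8\gamma|\partial S|.
\end{equation}
Taking $S=V$ shows that $\sum_{w\in T}\chi(w)y(w)$ is the integer in~\eqref{eq:parity}.

For an edge $e$ of $B$, let $\rho(e)=2r^{-1/3}+1/100$ if $e$ is special, and $\rho(e)=2r^{-1/3}$ otherwise. Form a network on $V\cup T$ by giving $e$ capacity $\rho(e)/r$ and joining each $w\in T$ to $L_w$ by edges of capacity $8/r$. Consider a cut separating two vertices of $T$. If one side has fewer than $r/2$ vertices of $V$, then at least $r/4$ of the new edges are cut. Otherwise~\eqref{eq:largecuts} applies. In both cases the capacity is at least $2$.

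Apply Lemma~\ref{lem:rounding} to $a=\chi y$, and write $a'=\chi z$ with $z:T\to\{0,1\}$. The cut defined by $S\cup T_S$, together with~\eqref{eq:thin}, gives
\begin{equation}\label{eq:integral}
r\Bigl|\sum_{w\in T_S}\chi(w)(y(w)-z(w))\Bigr|\le\rho(\partial S)+16\gamma|\partial S|.
\end{equation}
Let $U=\{w\in T:z(w)=1\}$. Taking $S=V$ and using~\eqref{eq:parity}, we see that $|U|+|V(F)|$ is even.

Form $H\subseteq G$ from $F$ by adding each $w\in U$ and joining it to the vertices with a lift in $L_w$. Give these edges weight $r/|L_w|=1+O(\eps)$, so that $w$ has weighted degree $r$. The remaining deficiency is described by
\[
c(v)=b(v)-\sum_{w\in U:\,v\in L_w}\frac r{|L_w|}\qquad(v\in V).
\]
As $r/|L_w|\le2$, inequalities~\eqref{eq:thin}, \eqref{eq:fractional} and~\eqref{eq:integral} imply
\[
\Bigl|\sum_{v\in S}\chi(v)c(v)\Bigr|\le\rho(\partial S)+28\gamma|\partial S|\le2\rho(\partial S)\qquad(S\subseteq V).
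\]
By max-flow min-cut again, there is a flow in $B$ with net outflow $\chi(v)c(v)$ at each $v$ and magnitude at most $2\rho(e)$ on each edge $e$. Let $f_e$ be its signed value from $V_+$ to $V_-$. Then $\sum_{e\ni v}f_e=c(v)$ for every $v\in V$.

Add to each weight $x'_e$ the values of $f$ on the lifts of $e$ in $B$. Every weighted degree in $H$ is now exactly $r$. A weight outside $J$ changes by at most $8r^{-1/3}$. A weight on $J$, which was lowered by $1/10$, changes by at most $8r^{-1/3}+1/25$. Thus all weights lie in $[3/4,1+O(\eps)]$.

Finally, every nontrivial cut of $F$ has at least $3r/4$ edges. This follows from the minimum degree if one side has fewer than $r/8$ vertices, and from Lemma~\ref{lem:connected}(c) otherwise. Each vertex of $U$ has at least $3r/4$ neighbours in $F$, so $H$ is also $(3r/4)$-edge-connected. This proves Lemma~\ref{lem:weighted}.

\section{The sharp thresholds for regular graphs}\label{sec:sharp}

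\begin{theorem}\label{thm:even}
For every sufficiently large even $r$ and every odd $k\ge r-r^{2/3}/10$, there is an $r$-regular graph with no $k$-regular subgraph.
\end{theorem}

\begin{theorem}\label{thm:odd}
Let $r$ be a sufficiently large odd integer and let $1\le k\le r$. Every $r$-regular graph has a $k$-regular subgraph if and only if $k$ is odd or $k<r+5-2\sqrt{r+3}$.
\end{theorem}

Both theorems rest on a construction that turns multigraph counterexamples into simple ones when $k\ge r-r^{2/3}/10$. The multigraph counterpart of Theorem~\ref{thm:odd} falls under Tashkinov's classification~\cite{Tas88}. Our contribution there is the passage to simple graphs, but we give the whole proof for completeness.

\subsection{The sharp construction}

\begin{lemma}\label{lem:gadget}
For every sufficiently large $r$, there is a bipartite graph $\Gamma$ with classes $\mathcal A,\mathcal B$ and maximum degree $r$ such that:
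\begin{enumerate}
\item[(a)] all vertices of $\mathcal A$ have degree $r$, and $\sum_{v\in\mathcal B}(r-d_\Gamma(v))=r$;
\item[(b)] at least $3r/4$ vertices have degree $r-1$;
\item[(c)] $\Gamma$ has no $k$-regular subgraph for any $k\ge r-r^{2/3}/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $s=\lfloor r^{2/3}/10\rfloor$, $D=\lfloor r^{1/3}\rfloor$ and $d=\lfloor r^{1/3}/4\rfloor$. Put
\[
w_i=(D+i)d\quad(1\le i\le D),\qquad w_0=r-\sum_{i=1}^Dw_i=(5/8+o(1))r.
\]
The graph consists of a set $T$ of $s+1$ vertices, a set $Z$ of $2D$ vertices, and blocks numbered $0,\ldots,D$. Each vertex of $T$ sends $w_i$ edges to block $i$. Each vertex of $Z$ sends a total of $r-s-1$ edges to the blocks. Since $2D(r-s-1)\ge Dr$, we can allocate the latter edges so that the number $e_i$ of edges from $T\cup Z$ to block $i$ is divisible by $r$ for every $i\ge1$. Then $e_0\equiv-h\pmod r$, where $h=2D(s+1)=(1/5+o(1))r$.

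Block $i$ has classes $A_i,B_i$ of sizes $r+a_i$ and $r$, where $a_i=\lfloor e_i/r\rfloor\le s+1+2D$. Join a set $X_i\subseteq A_i$ of size $w_i$ completely to $T$, and join each vertex of $Z$ to its allotted number of vertices of $A_i$. Inside the block, start with the complete bipartite graph. From each vertex of $A_i$ in turn, delete as many edges to $B_i$ as it has neighbours in $T\cup Z$, taking their ends in $B_i$ in one continuing cyclic order. All vertices in the blocks now have degree $r$, except for $r-h$ vertices of $B_0$, which have degree $r-1$. Thus (a) and (b) hold with $\mathcal A=\bigcup_iA_i$.

Suppose that $H\subseteq\Gamma$ is $k$-regular with $k\ge r-s$. It avoids $Z$, whose vertices have degree $r-s-1$. Let $j=|T\cap V(H)|$. The number of edges of $H$ between $T$ and $A_i$ equals $k|A_i\cap V(H)|-k|B_i\cap V(H)|$, a multiple of $k$. There are $jw_i$ edges available for this purpose, and the vertices of $T\cap V(H)$ leave at most $js$ edges unused in total. Writing $\xi=jd/k\le1/30$ and using braces for fractional parts, we get
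\begin{equation}\label{eq:residues}
\sum_{i=1}^D\{(D+i)\xi\}\le\frac{js}k\le\frac D{50}.
\end{equation}

If $0<2D\xi<1$, the left side equals $j(r-w_0)/k>js/k$, which is impossible. If $2D\xi\ge1$, put $u=\lceil1/(8\xi)\rceil\le D/4+1$. Then $1/8\le u\xi\le1/4$, so $(D+i)\xi$ and $(D+i+u)\xi$ cannot both have fractional part below $1/8$. Summing over $1\le i\le D-u$ shows that the left side of~\eqref{eq:residues} is at least $(D-u)/16>D/50$, which is also impossible. Hence $j=0$.

Each vertex of $X_i$ has thus lost $s+1$ neighbours, so $H$ avoids $X_i$. Since $w_i\ge(1/4-o(1))r^{2/3}>s+a_i$, fewer than $k$ vertices of $A_i$ remain, and $H$ avoids $B_i$ as well. Therefore $H$ has no edges, a contradiction.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $r$ be sufficiently large and $k\ge r-r^{2/3}/10$. If some $r$-regular multigraph $M$ has no $k$-regular subgraph, then the same is true of some simple $r$-regular graph.
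\end{lemma}

\begin{proof}
Orient $M$ with all in-degrees at most $\lceil r/2\rceil$. Replace each vertex by a copy of $\Gamma$, attaching its $r$ edge-ends so as to raise all degrees to $r$. By Lemma~\ref{lem:gadget}(b), we can attach all incoming ends to vertices of degree $r-1$. Every new edge then has an end receiving no other new edge-end, and both its ends lie in copies of $\mathcal B$. The resulting graph is therefore simple.

Let $H$ be a $k$-regular subgraph of it. Comparing degree sums on the two classes shows that the number of new edge-ends used by $H$ in any copy of $\Gamma$ is divisible by $k$. As $r<2k$, this number is $0$ or $k$. Since $M$ has no $k$-regular subgraph, $H$ uses no new edge. This contradicts Lemma~\ref{lem:gadget}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Apply Lemma~\ref{lem:transfer} to a single vertex with $r/2$ loops.
\end{proof}

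\subsection{Odd degrees}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Put $s=r-k$. By Theorem~\ref{thm:main}, we may assume $0<s\le r/2$. In a bridgeless multigraph whose nonloop edges all have weight $s/r$, inequality~\eqref{eq:edmonds} holds whenever $A\ne\emptyset$: one edge contributes $1-s/r$, and another contributes at least $s/r$. Let $G$ be a connected $r$-regular graph.

\emph{Odd $k$.} Here $s$ is even. If $G$ is bridgeless, Lemma~\ref{lem:edmonds} gives an $s$-factor, whose complement is a $k$-factor. Otherwise, let $K$ be a component left after deleting the bridges, and let $e$ be a bridge meeting $K$. If $e$ is the only such bridge, replace it by a loop of weight $s/(2r)$ at its end in $K$; this use of loops follows~\cite{Siv}. If there are several, take two copies of $K$ and replace each bridge by an edge joining the two copies of its end. Give all nonloop edges weight $s/r$.

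In either case, Lemma~\ref{lem:edmonds} gives an $s$-factor avoiding the replacement of $e$. Taking complements yields a set $E_{K,e}$ of edges of $G$ meeting $K$ that contains $e$ and has degree $k$ at every vertex of $K$. Now start with any bridge. Whenever a chosen bridge $e$ meets a component $K$ not yet treated, add $E_{K,e}$. The components form a tree, so the result is $k$-regular.

\emph{Even $k$ below the threshold.} Now $s$ is odd. With $h=(s+5)/2$, the largest product of two odd positive integers with sum $s+5$ is $h^2$ or $h^2-1$, whichever is odd. Hence $k<r+5-2\sqrt{r+3}$ holds exactly when
\begin{equation}\label{eq:product}
a(s+5-a)>r+2\quad\text{for some odd positive integer $a$.}
\end{equation}
Suppose this holds. We may take $a\in\{h-1,h\}$, so $a\ge5$ as $r$ is large. Setting $c=a-2$, we have $as>r$ and $a(s+2-c)>r-c$.

Note that $|\partial_GX|\equiv|X|\pmod2$ for every $X\subseteq V(G)$. If every set of odd size has at least $a$ boundary edges, then $G$ is bridgeless, and $as>r$ verifies~\eqref{eq:edmonds} for an $s$-factor when $A=\emptyset$. Thus $G$ has an $s$-factor and a $k$-factor.

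Otherwise, choose a minimal set $X$ of odd size with $|\partial_GX|\le c$. We show that $F=G[X]$ has a $k$-factor. Since $k$ is even, Tutte's factor theorem~\cite{Tutte} says that it suffices to prove
\[
\Theta:=k|S|-k|T|+\sum_{v\in T}d_{F-S}(v)-|\mathcal K|\ge0
\]
for all disjoint $S,T\subseteq X$, where $\mathcal K$ is the family of components $K$ of $F-S-T$ with $e(K,T)$ odd. The integer $\Theta$ is even. If $|T|\le|S|$, the inequality holds because each $K\in\mathcal K$ sends an edge to $T$.

Suppose that $|T|>|S|$. Put $\theta=1-1/a$ and $g(v)=r-d_F(v)$, so $g(X)\le c$. Comparing the degree sums over $S$ and $T$ gives
\[
\sum_{v\in T}d_{F-S}(v)\ge r(|T|-|S|)-g(T)+\sum_{K\in\mathcal K}e(K,S).
\]
The left side is also at least $\sum_{K\in\mathcal K}e(K,T)$. Averaging these bounds with coefficients $\theta$ and $1/a$ yields
\[
\Theta\ge\Bigl(s-\frac ra\Bigr)(|T|-|S|)-\theta g(T)+\sum_{K\in\mathcal K}\Bigl(\theta\,e(K,S)+\frac{e(K,T)}a-1\Bigr).
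\]
Each summand is at least $-\theta$, and is nonnegative if $e(K,S)>0$. It is also nonnegative if $e(K,S)=g(K)=0$, since then $K$ has odd size and the minimality of $X$ gives $e(K,T)\ge a$. Every summand is thus at least $-\theta g(K)$. We conclude that $\Theta\ge s-r/a-\theta c>-2$, and so $\Theta\ge0$.

\emph{The remaining even $k$.} Suppose that~\eqref{eq:product} fails, so $s=O(\sqrt r)$. For each odd $c$ with $1\le c\le r$, we construct a multigraph $M_c$ with no $k$-regular subgraph, in which a root has degree $r-c$ and all other vertices have degree $r$. For $c\ge s+2$, take one vertex with $(r-c)/2$ loops.

For $c\le s$, use downward induction. Put $m=s+2-c$, which is even. The failure of~\eqref{eq:product} at $a=c+2$ gives $m(c+2)\le r-c$. We can therefore write $r-c$ as a sum of $m$ odd integers $c_i\ge c+2$. Join a new root by $c_i$ parallel edges to the root of a copy of $M_{c_i}$, for each $i$. A subgraph with even degrees meets each cut in an even number of edges, so its degree at the new root is at most $r-c-m<k$. By induction, $M_c$ has no $k$-regular subgraph.

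Join the roots of two copies of $M_1$ by a bridge. The result is an $r$-regular multigraph with no $k$-regular subgraph, and Lemma~\ref{lem:transfer} completes the proof.
\end{proof}

\begin{remark}
The subgraph in Theorem~\ref{thm:main} cannot be required to cover a positive proportion of the vertices, even in a regular graph. Let $r$ be odd and let $k\ge(r+3)/2$ be even. Take $n$ divisible by $r+1$. On $\{1,\ldots,n\}$, join all pairs at distance at most $(r-1)/2$, and add a perfect matching of pairs at distance $(r+1)/2$. The least vertex of any subgraph has degree at most $(r+1)/2<k$. The total deficiency from degree $r$ is at most $r^2$, so this graph also shows that minimum degree cannot be replaced by average degree in Theorem~\ref{thm:main}.

Make the graph $r$-regular by attaching, through bridges, at most $r^2$ graphs of order $r+2$ that have one vertex of degree $r-1$ and all others of degree $r$; see~\cite[Section~4.3]{Siv}. A $k$-regular subgraph uses no bridge, so it has $O(r^3)$ vertices however large $n$ is. In the notation of~\cite{Siv}, $\delta_k(r)=1$.
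\end{remark}

\section{Concluding remarks}

For even $r$, let $s(r)$ be the least nonnegative integer such that every $r$-regular graph has a $k$-regular subgraph for all $1\le k\le r-s(r)$. Theorems~\ref{thm:main} and~\ref{thm:even} give $s(r)=\Theta(r^{2/3})$. We have not tried to optimize either constant.

\begin{problem}
Does $s(r)/r^{2/3}$ converge as $r\to\infty$ through even integers? If so, what is the limit?
\end{problem}

For irregular graphs, Theorem~\ref{thm:main} gives a regular subgraph of degree $(1-o(1))\delta$ when $\Delta/\delta\to1$ and $\delta\to\infty$. When $\Delta/\delta$ is a fixed constant greater than one, some positive fraction of $\delta$ is guaranteed by~\cite{CJMM}. We do not know the best such fraction.

\end{document}
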